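\documentclass[a4paper]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{reminder}[theorem]{Reminder}

\numberwithin{equation}{theorem}

\def\CC{{\mathbb C}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\bangle#1{{\langle #1 \rangle}}
\def\quot{/\!\!/}

\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
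\DeclareMathOperator{\supp}{supp}

\title[Series of terminal complete intersections]
{Terminal complete intersection singularities and contractions
form finitely many series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The three-dimensional terminal singularities are described by a
finite table. Its rows consist of congruences between weights
and of monomials required in the equation.
We prove that in every dimension there is such a table for
abelian quotients of complete intersections and, more generally,
for flips and divisorial contractions with a complete
intersection Cox ring, and that an algorithm computes it.
The main tool is a convex polyhedron which takes over the role
of the anticanonical complex when the equations have base points.
\end{abstract}

\maketitle

\section{Introduction}

Explicit birational geometry of threefolds rests on the
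classification of terminal singularities by Reid and
Mori~\cite{Mo,Re}, completed in~\cite{KSB}.
These singularities are cyclic quotients of smooth points or of
hypersurfaces.
Neither their index nor the degree of their equation is bounded,
and yet they fit into a finite table.
Lists of the same kind are known for the threefold flips given by
one equation~\cite{Br} and for threefold divisorial contractions
to points; see~\cite{Ka}.

In higher dimensions, the toric case is understood.
Borisov~\cite{Bo} deduced from a theorem of Lawrence~\cite{La}
that the $\QQ$-factorial toric terminal singularities of a given
dimension form finitely many series.
For the explicit list in dimension four see~\cite{MMM,IS},
and for weighted blow-ups see~\cite{SS}.
These results rely on the description of toric terminality
by lattice points in a simplex.
The anticanonical complex~\cite{BHHN} carries this description
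beyond toric varieties.
Hausen, Mauz and Wrobel~\cite{HMW} established it for
non-degenerate complete intersections of base point free divisors
in toric varieties and applied it to Fano threefolds.
In their setting, all discrepancies are inherited from the ambient
toric variety.
The non-toric rows of the threefold tables arise from equations
\emph{with} base points.

Here we allow arbitrary base points and show that a finite table
exists in every dimension.
We treat singularities and birational contractions
at the same time, over the field~$\CC$.
A \emph{graded system} $(Q,g)$ consists of an epimorphism
$Q \colon \ZZ^r \to K$ of abelian groups and non-zero polynomials
$$
g_1, \ldots, g_s \ \in \ \bangle{T_1, \ldots, T_r}^2
\ \subseteq \ \CC[T_1, \ldots, T_r]
$$
which are homogeneous for the weights $w_i := \deg(T_i) := Q(e_i)$.
The quasitorus $H := \Spec \CC[K]$ acts on the spectrum $\bar X$ of
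$R := \CC[T_1,\ldots,T_r]/\bangle{g_1,\ldots,g_s}$.
With $\kappa := \sum w_i - \sum \deg(g_j)$, we obtain a projective
morphism
$$
\pi \colon
X \ := \ \Proj \bigoplus_{k \ge 0} R_{k\kappa}
\ \longrightarrow \
Y \ := \ \Spec R_0 ,
$$
which we regard as a germ over the image $y \in Y$ of the origin.
The \emph{rank} of the system is $\rho := \dim K_\QQ$ and its
\emph{dimension} is $n := r-s-\rho$. We always assume $n \ge 2$.
The system is \emph{well formed} if the following usual conditions
on a presentation of a Cox ring hold; compare~\cite[Ch.~3]{ADHL}:
\begin{enumerate}
\item[(W1)]
any $r-1$ of the weights generate $K$ and, near the origin,
$\bar X$ is normal of dimension $r-s$ and meets each
$V(T_i,T_j)$, $i \ne j$, in codimension two;
\item[(W2)]
for every $i$, the class $\kappa$ lies in the interior of
$\cone(w_j; \ j \ne i) \subseteq K_\QQ$.
\end{enumerate}
Then $X$ is normal of dimension $n$ and $-K_X$ is $\pi$-ample.
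For $\rho = 0$, Condition~(W2) is void, and the germs $X = Y$ are
the quotients of normal complete intersection singularities by
finite diagonal groups acting freely in codimension one;
see Lemma~\ref{lem:coord}.
The case $\rho = 1$ comprises divisorial contractions,
flipping contractions and Mori fibre spaces.

For $v \in \QQ^r$, let $\ord_v(g_j)$ be the minimum of
$\bangle{u,v}$ over the monomials $T^u$ of~$g_j$.
We set $M := \ker(Q)$ and
\begin{gather*}
\varphi(v) \ := \ \sum_{i=1}^r v_i - \sum_{j=1}^s \ord_v(g_j),
\\
A \ := \ \{v \in \QQ^r_{\ge 0}; \ \varphi(v) \le 1\},
\qquad
N \ := \ \{v \in \QQ^r; \ \bangle{M,v} \subseteq \ZZ\}.
\end{gather*}
We call $A$ the \emph{anticanonical polyhedron}.
It is convex and contains $0,e_1,\ldots,e_r$.
Our first result is a terminality criterion.
Non-degeneracy is meant in the sense of
Definition~\ref{def:nondeg}; it holds if the
monomials of the $g_j$ have general coefficients.

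\begin{theorem}
\label{thm:criterion}
Let $(Q,g)$ be a graded system of dimension $n$ and rank $\rho$.
\begin{enumerate}
\item[(i)]
If the system is well formed, $\pi$ is birational and $X$ is
terminal, then
$$
A \cap N \ = \ \{0,e_1,\ldots,e_r\},
\qquad\qquad
s \ \le \ n+\rho-2.
$$
\item[(ii)]
If the system is non-degenerate and satisfies (W2) and
$A \cap N = \{0,e_1,\ldots,e_r\}$,
then it is well formed, $\pi$ is birational and $X$ is terminal.
\end{enumerate}
\end{theorem}

The rows of our table are built from two kinds of conditions.
\begin{itemize}
\item
For $1 \le j \le s$, a non-empty $I \subseteq \{1,\ldots,r\}$ and
$u \in \ZZ_{\ge 0}^I$, the \emph{monomial condition} $[j,I,u]$
says that $g_j$ has a monomial in which each $T_i$, $i \in I$,
has exponent at most $u_i$.
\item
For $u \in \ZZ^r$ and a subgroup $M' \subseteq \ZZ^r$,
the \emph{weight condition} $[u,M']$ says that $Q(u) \in Q(M')$.
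\end{itemize}
Typical instances are ``$T_1T_2$ occurs in $g_1$'',
``a power of $T_3$ occurs in $g_1$'', ``$w_1+w_2=0$''
and ``$w_3$ is a multiple of $w_1$''.
A \emph{series} is the set of all graded systems with given $r$
and $s$ that satisfy a given finite list of such conditions.
The following is the main result.

\begin{theorem}
\label{thm:main}
For all $n \ge 2$ and $\rho \ge 0$, there is a finite list of series
such that the following holds for every graded system of
dimension~$n$ and rank~$\rho$.
\begin{enumerate}
\item[(i)]
If the system is well formed, $\pi$ is birational and $X$ is terminal,
then the system belongs to a series of the list.
\item[(ii)]
If the system belongs to a series of the list, is non-degenerate and
satisfies~(W2), then it is well formed, $\pi$ is birational and $X$
is terminal.
\end{enumerate}
Moreover, there is an algorithm that computes such a list from $n$
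and $\rho$.
\end{theorem}

No bound on the weights, the index, the number of equations or
their degrees is assumed, and the singularities need not be isolated.
In~(i), the coefficients of the equations are arbitrary.
Thus the table says precisely which weights and which sets of
monomials occur.

We spell this out in the classical case.
A \emph{hyperquotient singularity of type}
$\frac{1}{m}(a_1,\ldots,a_{n+1};b)$, where
$\gcd(m,a_1,\ldots,a_{n+1}) = 1$,
is the quotient of a normal singular hypersurface germ
$0 \in V(g) \subseteq \CC^{n+1}$ by the group of $m$-th roots of unity,
acting with weights $a_i$ and freely in codimension one,
where $g$ is a polynomial of weight~$b$.

\begin{corollary}
\label{cor:hyperquot}
For every $n \ge 2$, one can compute finitely many finite systems
of conditions of the form
$$
\gcd(m,\lambda_1,\ldots,\lambda_k) \ \mid \ \lambda_0,
$$
with integral linear forms $\lambda_i$ in $a_1,\ldots,a_{n+1},b$,
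such that a terminal hyperquotient singularity of type
$\frac{1}{m}(a_1,\ldots,a_{n+1};b)$ exists if and only if
one of these systems is satisfied.
\end{corollary}

Mori fibre spaces are treated in Theorem~\ref{thm:fibre}.
We add some comments on earlier work and on the scope of the results.

\begin{remark}
For $s = \rho = 0$, the finiteness in Theorem~\ref{thm:main} is
Borisov's theorem~\cite{Bo}.
There, one fixed simplex is tested against varying groups.
In our case the polyhedron varies as well, and the number of
inequalities defining it is not bounded.
Passing to limits of closed subgroups of a compact torus and
cutting them with faces are ideas from~\cite{La,Bo}.
We let the Newton polyhedra degenerate together with the groups
and make the argument effective.
\end{remark}

\begin{remark}
For hyperquotient singularities, the inequality behind
Theorem~\ref{thm:criterion}~(i) is Reid's~\cite[Thm.~4.6]{Re}.
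We obtain it for complete intersections from the precise inversion of
adjunction of Nakamura and Shibata~\cite{NS}.
The reduction of contractions to finite quotients is a terminal
variant of the fact that varieties of Fano type have log terminal
Cox rings~\cite{GOST}.
Part~(ii) uses Khovanskii's resolution~\cite{Kh}, as does~\cite{HMW}.
\end{remark}

\begin{remark}
We do not write down the table in any dimension $n \ge 4$, and the
algorithm is not meant to be practical.
Some assumption on the coefficients is needed in
Theorem~\ref{thm:main}~(ii), as special coefficients may produce
worse singularities.
Finally, the complete intersection hypothesis is a true restriction.
Already in dimension four, terminal singularities of index one
can have arbitrarily large embedding dimension~\cite{Ko},
and we say nothing about these.
\end{remark}

\tableofcontents

\section{Graded systems and their discrepancies}

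This section fixes the notation and compares the log discrepancies of
$X$ with those of the finite quotients of $\bar X$.
We refer to~\cite{KM} for singularities and to~\cite{ADHL} for
quotients by quasitori.
We write $\supp(v) = \{i; \ v_i \ne 0\}$ for the support of a vector,
$|v|$ for its maximum norm, $e_I := \sum_{i \in I} e_i$ and
$e := e_1+\ldots+e_r$.

\begin{reminder}
Let $X$ be a normal $\QQ$-Gorenstein variety and $E$ a prime divisor
over $X$.
For a non-zero rational $k$-canonical form $\eta$ on $X$ set
$$
\lambda_E(\eta) \ := \ 1 + \frac{1}{k} \ord_E(\eta).
$$
If $\eta$ generates $\mathcal{O}_X(kK_X)$ at the generic point of the
centre of $E$, then $\lambda_E(\eta)$ is the
\emph{log discrepancy} $\ld(E,X)$.
The variety $X$ is terminal if $\ld(E,X) > 1$ for all exceptional~$E$,
and log terminal if $\ld(E,X) > 0$ for all $E$.
For log terminal $X$ and a scheme-theoretic point $x \in X$, we denote
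by $\mld_x(X)$ the minimum of $\ld(E,X)$ over all $E$ with centre
$\overline{\{x\}}$.
A top degree form with logarithmic poles on some smooth complete model
with normal crossing boundary has $\lambda_E \ge 0$ for all $E$.
This applies to every non-zero top degree wedge product of forms
$\dlog z = dz/z$.
\end{reminder}

Since we work over a germ of $Y$, we may replace $\bar X$ with
$\bar X_h$ for any $H$-invariant polynomial $h$ with $h(0) \ne 0$.
This removes any given closed $H$-invariant subset that misses the
origin, and we do so without further mention.

\begin{construction}
\label{constr:forms}
Let $(Q,g)$ be well formed. We may assume that $\bar X$ is a normal
variety.
Denote by $\hat X \subseteq \bar X$ the union of the sets $\bar X_f$,
where $f \in R_{k\kappa}$ and $k > 0$.
We have a good quotient $p \colon \hat X \to X$, and the affine sets
$X_f := \bar X_f \quot H$ with monomials $f$ cover $X$.

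Let $\bar X_0 \subseteq \bar X$ be the set of points with at most one
vanishing coordinate.
By~(W2), there is for each $i$ a monomial of some degree $k\kappa$,
$k>0$, involving precisely the $T_j$ with $j \ne i$.
Hence $\bar X_0 = p^{-1}(X_0)$ with an open set $X_0 \subseteq X$.
By~(W1), the map $\bar X_0 \to X_0$ is an $H$-torsor and
$\bar X \setminus \bar X_0$ is of codimension at least two.
All fibres of $p$ have dimension at least $\rho$, so
$X \setminus X_0$ is of codimension at least two as well.

Fix Laurent monomials $t_1,\ldots,t_\rho$ whose degrees form a basis of
$K_\QQ$. For a rational $k$-canonical form $\eta$ on $X$ put
$$
\tilde \eta
\ := \
p^*\eta \otimes (\dlog t_1 \wedge \ldots \wedge \dlog t_\rho)^{k}.
$$
This identifies the rational $k$-canonical forms on $X$ with the
$H$-invariant ones on~$\bar X$.
The second factor restricts to a fixed invariant volume form on the
fibres of the torsor. Therefore $\ddiv(\tilde\eta) = p^*\ddiv(\eta)$
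holds on $\bar X_0$.

The residue $\omega$ of
$dT_1 \wedge \ldots \wedge dT_r / (g_1 \cdots g_s)$ generates the
canonical sheaf of $\bar X$ and is homogeneous of degree~$\kappa$.
Every non-zero homogeneous rational function $f$ of degree $k\kappa$,
$k>0$, thus defines a $k$-canonical form $\eta_f$ on $X$ by
$$
\tilde \eta_f \ = \ \omega^k / f .
$$
For $f \in R_{k\kappa}$, the form $\eta_f$ generates
$\mathcal{O}_X(kK_X)$ on $X_f$.
In particular, $-K_X$ is $\QQ$-Cartier and $\pi$-ample.
\end{construction}

\begin{remark}
\label{rem:axes}
For a well formed system, we have $N \cap \QQ e_i = \ZZ e_i$,
because the $w_j$ with $j \ne i$ generate $K$.
Moreover, no $g_j$ is divisible by $T_i$.
Otherwise $\bar X \cap V(T_i)$ would be of dimension at least $r-s$,
hence equal to $\bar X$, whereas $\bar X$ has embedding dimension $r$
at the origin.
Consequently, $\varphi(e_i) = 1$.
\end{remark}

\begin{proposition}
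\label{prop:descent}
Let $(Q,g)$ be well formed with $X$ terminal, let $G \subseteq H$ be a
finite subgroup and set $V := \bar X/G$.
Then $V$ is log terminal and $\hat X/G$ is terminal.
If $\pi$ is birational, then $V$ is terminal.
\end{proposition}

\begin{proof}
The group $G$ acts freely in codimension one. Hence $\omega^k$
generates $\mathcal{O}_V(kK_V)$ whenever $|G|$ divides $k$.
Let $F$ be an exceptional prime divisor over $V$ with
$\ld(F,V) \le 1$. Its centre lies in the singular locus of $V$.
Note that $V$ is smooth over the smooth locus of $X_0$.

The restriction of a divisorial valuation to a subfield is trivial or
divisorial.
So the restriction of $\ord_F$ to $\CC(X)$ is
$c \cdot \ord_E$ with $c \in \ZZ_{\ge 0}$ and a prime divisor $E$
over~$X$. Here $E$ has a centre on $X$ because $\pi$ is proper;
for $c=0$ we take any $E$.
Choose $k$ divisible by $|G|$ and $f \in R_{k\kappa}$ such that $X_f$
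meets the centre of~$E$.
Let $z_1$ be a local equation of $E$ and let $z_2,\ldots,z_n$ be units
along $E$ which restrict to a transcendence basis of $\CC(E)$.
Then
$$
\eta_f \ = \ h \cdot (\dlog z_1 \wedge \ldots \wedge \dlog z_n)^k,
\qquad
\ord_E(h) \ = \ k \ld(E,X).
$$
Up to a constant, $\omega^k = f \tilde\eta_f$ is the product of $fh$
with the $k$-th power of a wedge product of logarithmic differentials
of functions on $V$. This gives
\begin{equation}
\label{eq:descent}
\ld(F,V) \ \ge \ c \cdot \ld(E,X) + \frac{1}{k} \ord_F(f).
\end{equation}

Suppose $c > 0$. Then $\ld(E,X) = 1$ and $\ord_F(f) = 0$.
Thus $E$ is a divisor on $X$, and the generic point of the centre of $F$
lies in $\hat X/G$ over the generic point of $E$.
There $V$ is smooth, a contradiction.

Hence $c=0$, and the centre of $F$ dominates $Y$.
If it met $\hat X/G$, it would dominate $X$ and again meet the smooth
locus of $V$.
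So it misses $\hat X/G$, which shows that $\hat X/G$ is terminal.
Moreover, $\ord_F(f) > 0$, and~\eqref{eq:descent} shows that $V$ is log
terminal.

Finally, let $\pi$ be birational.
Every component of $\bar X \cap V(T_1 \cdots T_r)$ meets $\bar X_0$ and
lies over a divisor of $X$, so it does not dominate $Y$.
These components cover $\bar X \setminus \hat X$.
Therefore no $F$ as above exists.
\end{proof}

For finite groups, the condition on the sets $V(T_i,T_j)$ in~(W1) is
only a matter of choosing coordinates.

\begin{lemma}
\label{lem:coord}
Let $(Q,g)$ be a graded system of rank zero such that, near the origin,
$\bar X$ is normal of dimension $r-s$ and $H$ acts freely in codimension
one.
Then an $H$-equivariant analytic change of coordinates turns it into a
well formed system with the same weights and the same degrees
$\deg(g_j)$.
\end{lemma}

\begin{proof}
No element $\ne 1$ of $H$ fixes a hyperplane $V(T_i)$ pointwise, so any
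$r-1$ weights generate $K$.
Consider the maps $\psi = (T_1+q_1,\ldots,T_r+q_r)$, where $q_i$ runs
through a large finite-dimensional space of polynomials of degree
$w_i$ in $\bangle{T_1,\ldots,T_r}^2$.
They are equivariant local automorphisms at the origin.
If $x \ne 0$ has trivial stabilizer, then the weights of its non-zero
coordinates generate the finite group $K$ as a monoid.
Hence the affine linear map $q \mapsto \psi(x)$ is onto $\CC^r$.
Counting dimensions shows that for general $q$, the set of such points
$x \in V(T_i,T_j)$ with $\psi(x) \in \bar X$ has dimension at most
$r-2-s$.
The remaining points of $\psi^{-1}(\bar X)$ form, near the origin, a set
of codimension at least two.
So the $g_j \circ \psi$ are as wanted.
\end{proof}

\section{The anticanonical polyhedron}

We prove Theorem~\ref{thm:criterion}.
Lemma~\ref{lem:upper} produces a divisor of small log discrepancy
from a point of $A \cap N$.
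For non-degenerate systems, Proposition~\ref{prop:sufficient} goes the
opposite way.
We use the following two results.

\begin{reminder}
\label{rem:pia}
Let $G \subseteq \mathrm{GL}_l(\CC)$ be a finite group of order $d$
without pseudo-reflections.
Let $\bar V \subseteq \CC^l$ be a subvariety of codimension $c$ defined
by $G$-semi-invariant polynomials $f_1,\ldots,f_c$.
Assume that $V = \bar V/G$ is log terminal and meets the branch locus of
$\CC^l \to \CC^l/G$ in codimension at least two.
Then, by~\cite[Thm.~1.5]{NS}, every closed point $x \in V$ satisfies
$$
\mld_x(V) \ = \ \mld_x\bigl(\CC^l/G, \ (f_1^d \cdots f_c^d)^{1/d}\bigr).
$$
Moreover, if $W$ is a closed subvariety of a log terminal variety $V$,
with generic point $\xi$ and a general closed point $x$, then
$\mld_x(V) = \mld_\xi(V) + \dim(W)$; see~\cite[Prop.~2.1]{Am}.
\end{reminder}

\begin{lemma}
\label{lem:upper}
Let $(Q,g)$ be well formed and $0 \ne v \in N \cap \QQ^r_{\ge 0}$.
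Let $G \subseteq H$ be the finite group generated by
$\exp(2\pi \sqrt{-1}\, v)$ and assume that $V = \bar X/G$ is log terminal.
Let $W$ be a component of $\bar X \cap V(T_i; \ i \in \supp(v))$ and
$\xi$ the generic point of its image in~$V$. Then
$$
\mld_\xi(V) \ \le \ \varphi(v).
$$
\end{lemma}

\begin{proof}
Recall that $\bar X$ has been localized at an invariant polynomial $h$.
We embed it into $\CC^{r+1}$ by means of an invariant variable $T_0$ and
the extra equation $g_0 := T_0h-1$.
By~(W1), the assumptions of Reminder~\ref{rem:pia} are satisfied.

Set $I := \supp(v)$ and let $k$ be the number of indices $1 \le j \le s$
with $\ord_v(g_j) = 0$.
The other $g_j$ vanish on $V(T_i; \ i \in I)$, whence
$$
\dim(W) \ \ge \ r - \#I - k.
$$
Take a general point $x \in W$. It is fixed by $G$.
We give the coordinate $T_i - x_i$ the weight $v_i' := v_i$ for
$i \in I$ and the weight $v_i' := 1$ for all other $0 \le i \le r$.
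Then $\ord_{v'}(g_j) \ge \ord_v(g_j)$ for $1 \le j \le s$.
The $k$ equations with $\ord_v(g_j) = 0$ and the equation $g_0$ are
$G$-invariant and vanish at $x$. Their $v'$-orders are therefore positive
integers.

In the new coordinates, $\CC^{r+1}/G$ is an affine toric variety, and $v'$
is a lattice vector in the interior of its cone.
It is a positive integral multiple of a primitive one, which defines a
divisor with centre the image of $x$.
As the minimal log discrepancy is non-negative, Reminder~\ref{rem:pia}
yields
\begin{align*}
\mld_\xi(V) + \dim(W)
& \ \le \ \sum_{i=0}^r v_i' - \sum_{j=0}^s \ord_{v'}(g_j)
\\
& \ \le \ \varphi(v) + (r+1-\#I) - (k+1)
\ \le \ \varphi(v) + \dim(W). \qedhere
\end{align*}
\end{proof}

\begin{definition}
For a well formed system, a subset $I \subseteq \{1,\ldots,r\}$ is
\emph{relevant} if $V(T_i; \ i \in I)$ meets $\hat X$ over every
neighbourhood of $y \in Y$.
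\end{definition}

\begin{proposition}
\label{prop:necessary}
Let $(Q,g)$ be well formed with $X$ terminal.
\begin{enumerate}
\item[(i)]
No point of $A \cap N$ other than $0,e_1,\ldots,e_r$ has relevant
support, and we have $s \le n+\rho-1$.
\item[(ii)]
If $\pi$ is birational, then $A \cap N = \{0,e_1,\ldots,e_r\}$ and
$s \le n+\rho-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $v \in A \cap N$ differ from $0,e_1,\ldots,e_r$.
By Remark~\ref{rem:axes}, its support has at least two elements.
Thus every $W$ as in Lemma~\ref{lem:upper} is of codimension at least
two in $\bar X$, and there is such a $W$ through the origin.
By Proposition~\ref{prop:descent}, the lemma applies. It shows that
$\bar X/G$ is not terminal at the generic point of the image of $W$.
Again by Proposition~\ref{prop:descent}, no such $W$ meets $\hat X$, and
$\pi$ is not birational.

For $v = e$, the lemma gives $0 < \varphi(e) \le r-2s$.
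In the birational case, we even have $\varphi(e) > 1$.
The bounds follow from $r-s = n+\rho$.
\end{proof}

\begin{definition}
\label{def:nondeg}
For $v \in \QQ^r$, let $g_j^v$ be the sum of the terms of $g_j$ of
lowest $v$-weight.
The system is \emph{non-degenerate} if, for all $v \in \QQ^r$ and
$J \subseteq \{1,\ldots,s\}$, the differentials of the $g_j^v$, $j \in J$,
are linearly independent at all their common zeroes in the torus $\TT^r$.
\end{definition}

This is Khovanskii's condition, imposed on all subsystems.
For fixed sets of monomials, it holds for general
coefficients~\cite{Kh}.

\begin{lemma}
\label{lem:log}
Let $(Q,g)$ be well formed and non-degenerate.
Choose a monomial $T^{u_j}$ of each $g_j$ and set
$\ell := e - u_1 - \ldots - u_s$.
Then $T^\ell$ is of degree $\kappa$, and
$\lambda_E(\eta_{T^\ell}) \ge 0$ holds for all prime divisors $E$
over $X$.
\end{lemma}

\begin{proof}
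The $f_j := g_j/T^{u_j}$ form a non-degenerate system of Laurent
polynomials on the torus $\TT^r/H = \Spec \CC[M]$, and $X$ is birational
to a component of its zero set.
Let $\chi_1,\ldots,\chi_{r-\rho}$ be coordinates of this torus.
By Construction~\ref{constr:forms}, the form $\eta_{T^\ell}$ is a
constant multiple of the residue of
$$
\frac{\dlog \chi_1 \wedge \ldots \wedge \dlog \chi_{r-\rho}}
{f_1 \cdots f_s}.
$$
Take a smooth complete toric variety whose fan refines the normal fans
of the Newton polytopes of the $f_j$.
There, the closures of the $V(f_j)$ cut out a smooth complete intersection
which is transversal to all orbits;
see~\cite{Kh} or~\cite[Secs.~3 and~4]{HMW}.
Each Newton polytope contains the origin.
Hence, on each affine toric chart, $1/f_j$ is a regular monomial divided by
an equation of the closure of $V(f_j)$.
So the residue has logarithmic poles along the boundary.
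\end{proof}

\begin{proposition}
\label{prop:sufficient}
Let $(Q,g)$ be well formed and non-degenerate.
If no point of $A \cap N$ other than $0,e_1,\ldots,e_r$ has relevant
support, then $X$ is terminal.
\end{proposition}

\begin{proof}
We shrink $Y$ so that $V(T_i; \ i \in I)$ meets $\hat X$ only for
relevant $I$.
By Remark~\ref{rem:axes}, the restriction of $g_j$ to $V(T_i)$ is
$g_j^{e_i}$. Non-degeneracy for $v = 0, e_1,\ldots,e_r$ thus shows that
$\bar X_0$ and $X_0$ are smooth.

Suppose that $E$ is an exceptional divisor over $X$ with
$\ld(E,X) \le 1$.
Choose a monomial $T^b$ of degree $k\kappa$ such that $X_{T^b}$ meets the
centre of $E$.
The homomorphism $M \to \ZZ$, $m \mapsto \ord_E(T^m)$ is non-negative on
all $m$ with $m_i \ge 0$ for $i \notin \supp(b)$.
By Farkas' lemma, there is a $v \in \QQ^r_{\ge 0}$ with
$$
\bangle{b,v} \ = \ 0,
\qquad\qquad
\ord_E(T^m) \ = \ \bangle{m,v} \quad \text{for all } m \in M.
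$$
In particular, $v \in N$.
For $\ell$ as in Lemma~\ref{lem:log}, we have
$\eta_{T^b} = T^{k\ell-b} \, \eta_{T^\ell}^k$ and hence
$$
\ld(E,X)
\ = \
\lambda_E(\eta_{T^\ell}) + \bangle{\ell,v}
\ \ge \
\bangle{\ell,v}.
$$
The maximum of the right hand side over all $\ell$ is $\varphi(v)$.
Thus $\varphi(v) \le \ld(E,X)$, and $v \in A$.

We check that $\supp(v)$ is relevant.
Take a point $x \in \bar X_{T^b}$ with closed $H$-orbit lying over the
centre of $E$.
Invariant functions separate this orbit from the zero set of the product
of the $T_i$ with $x_i \ne 0$.
So there is an invariant monomial $T^m$, regular on the chart $T^b \ne 0$
and non-zero at $x$, with $m_i > 0$ for all
$i \in \supp(x) \setminus \supp(b)$.
From $\bangle{m,v} = \ord_E(T^m) = 0$ we infer that $x_i = 0$ for all
$i \in \supp(v)$, as wanted.

By assumption, $v \in \{0,e_i\}$ holds for some $i$.
After replacing $T^b$ with a power, (W2) provides a monomial $T^{b'}$ of the
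same degree with $\supp(b') = \{j; \ j \ne i\}$.
Then $\ord_E(T^{b'-b}) = 0$. So the centre of $E$ meets the smooth set
$X_{T^{b'}} \subseteq X_0$, which contradicts $\ld(E,X) \le 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Assertion~(i) is Proposition~\ref{prop:necessary}~(ii).
For~(ii), we first verify~(W1).
If the $w_j$ with $j \ne i$ did not generate $K$, then $e_i/d$ would lie in
$A \cap N$ for some $d > 1$.
From $2e_i \notin A$ we get $\varphi(e_i) = 1$, so no $g_j$ is divisible by
$T_i$.
By non-degeneracy, the points of $\bar X$ with at most one vanishing
coordinate form a smooth scheme of codimension $s$.

Now let $\#I \ge 2$, and let $k$ be the number of those $g_j$ which do not
vanish identically on $V(T_i; \ i \in I)$. Then
$$
2 \ \le \ \varphi(e_I) \ \le \ \#I - (s-k).
$$
Apply non-degeneracy to $v = e_I$ and these $k$ equations.
It shows that the points of $\bar X$ whose vanishing coordinates are
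precisely those in $I$ form a set of dimension at most
$r - \#I - k \le r-s-2$.
As all components of $\bar X$ have dimension at least $r-s$, we see that
$\bar X$ is a complete intersection which is regular in codimension one.
It is therefore normal, and~(W1) holds.

No non-zero $v \in \QQ^r_{\ge 0}$ is orthogonal to $M$, since all small
positive multiples of $v$ would lie in $A \cap N$.
By duality, $M$ contains a vector $m$ with strictly positive entries.
The quotient of $\bar X_{T^m} = \bar X \cap \TT^r$ is open in both $X$
and $Y$, so $\pi$ is birational.
Proposition~\ref{prop:sufficient} shows that $X$ is terminal.
\end{proof}

\begin{example}
Take $r=4$, $s=1$ and the series given by the following conditions:
$g_1$ contains $T_1T_2$, a power of $T_3$ and a power of $T_4$, and
$$
w_1+w_2 = 0, \qquad w_4 = 0, \qquad
w_1 \in \ZZ w_3, \qquad w_3 \in \ZZ w_1 .
$$
Let $v \in A \cap N$.
If $v_3 = 0$, then $v$ is integral and $\varphi(v) = \sum v_i$.
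If $v_3 > 0$, then $\varphi(v) \ge v_3+v_4$ forces $v_4 = 0$.
Hence $\varphi(v) = v_1+v_2+v_3$, which forces $v_1=v_2=0$ and $v = e_3$.
So the criterion is satisfied. This is the row $cA/m$ of~\cite{Mo}.
\end{example}

\begin{example}
Let $a,b,c$ be positive integers with $\gcd(a,c) = 1$ and $a-b = kc$, where
$k \ge 2$. Consider
$$
K = \ZZ, \qquad
(w_1,\ldots,w_5) = (a,-b,c,1,-c), \qquad
g_1 = T_1T_2 + T_3^k + T_4^{kc}.
$$
Let $v \in A \cap N$.
If $v_4 = 0$, then $v$ is integral and $\varphi(v) = \sum v_i$.
If $v_4 > 0$, then $v_3+v_5 \in \ZZ$ and $\varphi(v) \ge v_3+v_4+v_5$ force
$v_3=v_5=0$.
Then $v_1+v_2 \in \ZZ$ and $\varphi(v) = v_1+v_2+v_4$, which leads to
$v = e_4$.
We obtain terminal threefold flipping contractions of the kind studied
in~\cite{Br}.
\end{example}

\section{Finitely many series}

In this section we prove Theorem~\ref{thm:main} and
Corollary~\ref{cor:hyperquot}.
It remains to express the absence of points in $A \cap N$ by finitely many
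monomial and weight conditions.
We do this for one face of the orthant at a time.
The first step is a quantitative form of Kronecker's approximation theorem,
proved by the classical method of Bohr and Jessen~\cite{BJ}.

\begin{lemma}
\label{lem:kronecker}
Let $0 < \delta < 1/2$ and $B \in \ZZ_{\ge 1}$ satisfy
$(2B+1)^r \cos(\pi\delta)^{2B} < 1$.
Let $\Lambda \subseteq \ZZ^r$ be a subgroup and $v \in \QQ^r$ a vector with
$\bangle{u,v} \in \ZZ$ for all $u \in \Lambda$ with $|u| \le B$.
Then there is a $v' \in \QQ^r$ with $\bangle{\Lambda,v'} \subseteq \ZZ$ and
$|v-v'| < \delta$.
\end{lemma}

\begin{proof}
On $\RR^r/\ZZ^r$, consider the function
$$
P(x)
\ := \
\prod_{i=1}^r \cos(\pi(x_i-v_i))^{2B}
\ = \
\sum_{|u| \le B} c_u \exp\bigl(2\pi\sqrt{-1}\,\bangle{u,x-v}\bigr).
$$
The $c_u$ are positive and sum up to one, and $c_0$ is the largest of them.
The mean value of $P$ over the compact group
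$C := \{x; \ \bangle{\Lambda,x} \subseteq \ZZ\}$ equals
$$
\sum_{u \in \Lambda, \ |u| \le B} c_u
\ \ge \ (2B+1)^{-r}
\ > \ \cos(\pi\delta)^{2B}.
$$
Torsion points are dense in $C$, so $P(x) > \cos(\pi\delta)^{2B}$ holds at
one of them.
Then every $x_i - v_i$ has distance less than $\delta$ from an integer, and a
suitable lift $v'$ of $x$ is as wanted.
\end{proof}

Fix $r$, $s$ and a non-empty set $I \subseteq \{1,\ldots,r\}$.
We view $\ZZ^I$ as a subgroup of $\ZZ^r$.
An \emph{$I$-vector} is a vector in $\QQ^r_{\ge 0}$ with support $I$ which is
none of $e_1,\ldots,e_r$.
A graded system is \emph{$I$-empty} if $A \cap N$ contains no $I$-vector.
The following data stand for limits of graded systems.

\begin{construction}
\label{constr:model}
A \emph{model} $\mathfrak{m}$ consists of two pieces of data.
The first is a tuple of possibly empty subsets
$S_1,\ldots,S_s \subseteq \ZZ^I_{\ge 0}$ with
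$S_j + \ZZ^I_{\ge 0} \subseteq S_j$.
By Dickson's lemma, each $S_j$ has only finitely many minimal elements.
So we have a finite set
$$
L \ := \ \{e_I - u_1 - \ldots - u_s; \ u_j \in S_j \text{ minimal}\}
\ \subseteq \ \ZZ^I.
$$
For $U \subseteq L$, let $M_U \subseteq \ZZ^r$ be the subgroup generated by
$U$ and the $e_i$ with $i \notin I$.
The second piece of data is a subgroup $\Lambda_U \subseteq \ZZ^r$, given by
finitely many generators, for each $U \subseteq L$.

The \emph{series of $\mathfrak{m}$} is defined by the conditions $[j,I,u]$
for the minimal $u \in S_j$ and the conditions $[u,M_U]$ for the generators
$u$ of $\Lambda_U$.
A graded system is \emph{$B$-close} to $\mathfrak{m}$ if, for all $j$ and $U$
and all vectors $u$ with $|u| \le B$, we have
$$
[j,I,u] \text{ holds} \iff u \in S_j,
\qquad\qquad
[u,M_U] \text{ holds} \iff u \in \Lambda_U.
$$
\end{construction}

\begin{lemma}
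\label{lem:dichotomy}
Given a model $\mathfrak{m}$, one can compute an integer $B(\mathfrak{m})$
and single out one of the following statements which is true.
\begin{enumerate}
\item[(a)]
All systems in the series of $\mathfrak{m}$ are $I$-empty, and all systems
that are $B(\mathfrak{m})$-close to $\mathfrak{m}$ belong to this series.
\item[(b)]
No system that is $B(\mathfrak{m})$-close to $\mathfrak{m}$ is $I$-empty.
\end{enumerate}
\end{lemma}

\begin{proof}
If some $S_j$ is empty, put $B(\mathfrak{m}) := r$.
In an $r$-close system, each monomial of $g_j$ has an exponent greater than
$r$ at some $T_i$, $i \in I$.
Thus $\varphi(2e_I) < 0$, and~(b) holds.

Now let all $S_j$ be non-empty. For $v \in \QQ^I_{\ge 0}$ set
\begin{gather*}
\psi(v)
\ := \ \max_{\ell \in L} \bangle{\ell,v}
\ = \ \sum_{i \in I} v_i - \sum_{j=1}^s \min_{u \in S_j} \bangle{u,v},
\\
U(v) \ := \ \{\ell \in L; \ \bangle{\ell,v} = 1\}.
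\end{gather*}
We ask for an $I$-vector $v$ with
\begin{equation}
\label{eq:witness}
\psi(v) \ \le \ 1,
\qquad\qquad
\bangle{\Lambda_{U(v)},v} \ \subseteq \ \ZZ.
\end{equation}
Once $U(v)$ is prescribed, these are finitely many rational linear equations,
inequalities and integrality constraints.
So one can decide whether such a $v$ exists, see~\cite{We}, and find one if
it does.

\emph{Suppose that there is no such $v$.}
Let $B(\mathfrak{m})$ bound the norms of the minimal elements of the $S_j$
and of the generators of the $\Lambda_U$. Then the second part of~(a) is
clear.
Assume that a system in the series has an $I$-vector $v \in A \cap N$.
The monomial conditions give $\psi(v) \le \varphi(v) \le 1$.
With $U := U(v)$, the vector $v$ takes integral values on $M$ and on $M_U$.
The weight conditions say that $\Lambda_U \subseteq M + M_U$.
So $v$ satisfies~\eqref{eq:witness}, a contradiction. Thus~(a) holds.

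\emph{Suppose that there is such a $v$}, and put $U := U(v)$.
Choose a rational $0 < \delta < 1/2$ so small that every $v' \in \QQ^I$ with
$|v-v'| < \delta$ is an $I$-vector and satisfies
\begin{gather*}
v_i' > \delta \ \text{ for } i \in I,
\\
\bangle{\ell,v'} < 1 \ \text{ for } \ell \in L \setminus U,
\qquad
0 < \bangle{\ell,v'} < 2 \ \text{ for } \ell \in U.
\end{gather*}
Then choose $B = B(\mathfrak{m})$ as in Lemma~\ref{lem:kronecker} and so large
that $\delta B \ge \bangle{u,v+e_I}$ holds for all minimal elements $u$ of
all $S_j$.

Consider a system that is $B$-close to $\mathfrak{m}$.
Every $u \in M + M_U$ with $|u| \le B$ lies in $\Lambda_U$ and hence satisfies
$\bangle{u,v} \in \ZZ$.
Lemma~\ref{lem:kronecker} provides a $v' \in N$ with $|v-v'| < \delta$ which
takes integral values on $M_U$.
This forces $v_i' = 0$ for $i \notin I$, and then $\bangle{\ell,v'} = 1$ for
$\ell \in U$.
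So $v'$ is an $I$-vector with $\psi(v') \le 1$.

Let $u \in \ZZ^I_{\ge 0}$ consist of the exponents of the $T_i$, $i \in I$, in
some monomial of $g_j$.
If $|u| \le B$, then $u \in S_j$. If $|u| > B$, then
$\bangle{u,v'} > \delta B$.
In both cases, $\bangle{u,v'}$ is at least the minimum of $v'$ on $S_j$.
We conclude $\varphi(v') \le \psi(v') \le 1$. Thus $v' \in A \cap N$,
and~(b) holds.
\end{proof}

\begin{proposition}
\label{prop:finite}
From $r$, $s$ and $I$, one can compute finitely many series whose union is
the set of all $I$-empty graded systems.
\end{proposition}

\begin{proof}
Let $\mathcal{C}$ be the countable set of all conditions $[j,I,u]$ and
$[u,M']$, and let $\Omega := \{0,1\}^{\mathcal{C}}$ be the compact space of all
assignments of truth values to them.
Every graded system defines a point of $\Omega$.
By a cylinder we mean an open subset of $\Omega$ given by prescribing finitely
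many values.

Call a point of $\Omega$ \emph{consistent} if, for each $j$, the set of $u$
with $[j,I,u]$ true is stable under adding $\ZZ^I_{\ge 0}$ and, for each $M'$,
the set of $u$ with $[u,M']$ true is a subgroup of $\ZZ^r$.
Graded systems define consistent points.
Each violation of consistency involves at most three conditions.
So the inconsistent points form the union of an explicitly enumerable family
of cylinders.

For a model $\mathfrak{m}$, let $\Omega(\mathfrak{m})$ be the cylinder given by
the truth values required for being $B(\mathfrak{m})$-close to $\mathfrak{m}$.
Every consistent point lies in such a cylinder:
first define $S_j$ as the set of $u$ with $[j,I,u]$ true, which determines $L$
and the $M_U$, and then define $\Lambda_U$ as the group of $u$ with $[u,M_U]$
true.

Hence the two families of cylinders cover $\Omega$, and finitely many of the
cylinders suffice.
By Lemma~\ref{lem:dichotomy}, we can enumerate both families.
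Whether finitely many cylinders cover $\Omega$ is a finite check.
So we find a finite cover after finitely many steps.

Take the series of those models in this cover for which
Lemma~\ref{lem:dichotomy} returns~(a). They consist of $I$-empty systems.
Conversely, an $I$-empty system lies in some $\Omega(\mathfrak{m})$ of the
cover. Statement~(b) fails for this $\mathfrak{m}$, so the system belongs to
one of the chosen series.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0 \le s \le n+\rho-2$ and $r := n+\rho+s$.
We have $A \cap N = \{0,e_1,\ldots,e_r\}$ if and only if the system is $I$-empty
for all non-empty $I$.
A finite intersection of series is a series.
So Proposition~\ref{prop:finite} computes finitely many series whose union is
the set of these systems.
Collect them for all $s$.
Then Assertions~(i) and~(ii) follow from the respective parts of
Theorem~\ref{thm:criterion}.
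\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyperquot}]
Here $s = 1$, $r = n+1$, $K = \ZZ/m\ZZ$ and $w_i = a_i$.
We use Lemma~\ref{lem:coord}, Theorem~\ref{thm:main} and the fact that general
coefficients are non-degenerate.
They show that a terminal singularity of the given type exists if and only if,
for one of the series, the weight conditions hold and each monomial condition
is met by some monomial of weight $b$ in $\bangle{T_1,\ldots,T_r}^2$.

If $u_1,\ldots,u_k$ generate $M'$, then the weight condition $[u,M']$ reads
$$
\gcd(m,\bangle{u_1,a},\ldots,\bangle{u_k,a}) \ \mid \ \bangle{u,a}.
$$
The monomial condition $[1,I,u]$ can be met if and only if
$$
\gcd(m, a_i; \ i \notin I) \ \mid \ b - \bangle{u',a}
$$
holds for one of the finitely many $u' \in \ZZ^I_{\ge 0}$ with $u'_i \le u_i$
for all $i \in I$.
Here, for $I = \{1,\ldots,r\}$, we only admit $u'$ with $\sum u_i' \ge 2$.
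Distributing over these alternatives gives the assertion.
\end{proof}

If $\pi$ is of fibre type, then $A \cap N$ contains vectors orthogonal to $M$,
and one has to record which coordinate strata are met.
With this modification, there is again a finite table.

\begin{theorem}
\label{thm:fibre}
Fix $n$ and $\rho$. For well formed systems of dimension $n$ and rank~$\rho$
with $X$ terminal, there are only finitely many possibilities for $r$, $s$
and the collection $\mathcal{I}$ of relevant sets.
For each triple $(r,s,\mathcal{I})$, one can compute finitely many series such
that the following holds for all well formed systems with these data.
If $X$ is terminal, then the system belongs to one of the series, and for
non-degenerate systems the converse is true.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:necessary}~(i) bounds $s$ and $r$ and shows that
terminality implies $I$-emptiness for all non-empty $I \in \mathcal{I}$.
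Proposition~\ref{prop:sufficient} gives the converse for non-degenerate
systems. Now apply Proposition~\ref{prop:finite} to these sets $I$.
\end{proof}

\end{document}
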